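\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\titleformat{\section}[block]{}{\thesection.}{1ex}{\centering}[]
\titleformat{\subsection}[runin]{\bf}{\thesubsection.}{1ex}{}[]

\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}\newcommand{\bS}{\mathbf S}\newcommand{\bC}{\mathbf C}
\newcommand{\bK}{\mathbf K}\newcommand{\bH}{\mathbf H}
\newcommand{\sG}{\mathsf G}\newcommand{\sL}{\mathsf L}\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}\newcommand{\sB}{\mathsf B}\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cF}{\mathcal F}
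\newcommand{\cA}{\mathcal A}\newcommand{\fc}{\mathfrak c}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Wr}{Wr}\DeclareMathOperator{\rk}{rk}

\title{On the Alperin--McKay conjecture \\ and blocks of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
ABSTRACT. We prove the Alperin--McKay conjecture for all odd primes. Together with Ruhstorfer's theorem for the prime $2$, this settles the conjecture. The main step is a construction, uniform in the Lie type, of the character bijections required by Sp\"ath's inductive condition. They come from the monodromy of a family of Deligne--Lusztig varieties.
\end{quote}

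\section{INTRODUCTION}

Let $\ell$ be a prime and let $b$ be an $\ell$-block of a finite group $G$, with defect group $D$. A character $\chi\in\Irr(b)$ has \textit{height zero} if $\chi(1)_\ell=|G:D|_\ell$, and the set of these characters is denoted by $\Irr_0(b)$. The \textit{Alperin--McKay conjecture} \cite{Al} asserts that their number can be computed in $N_G(D)$.

Sp\"ath \cite{Sp1} reduced the conjecture to an inductive condition on simple groups. Ruhstorfer \cite{Ru3} then proved it for $\ell=2$, and Cabanes and Sp\"ath \cite{CS} completed the proof of the McKay conjecture, which ignores blocks. For odd $\ell$ the inductive condition is known for blocks with cyclic defect groups \cite{KS} and, when $\ell\geq5$, for large families of groups of types $A$, $B$ and $C$ (see \cite{Ru2}). The groups of Lie type in non-defining characteristic have been the remaining obstacle. We treat all of them for all odd $\ell$, and so obtain the following.

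\begin{theorem}\label{thm:main}
Let $b$ be an $\ell$-block of a finite group $G$ with defect group $D$, and let $c$ be its Brauer correspondent in $N_G(D)$. Then $|\Irr_0(b)|=|\Irr_0(c)|$.
\end{theorem}

The blocks of a finite reductive group are described by $e$-cuspidal pairs $(\bL,\lambda)$. In her work on Morita Frobenius numbers, Farrell \cite[Theorem 5.4]{Fa} uses a theorem of Puig to compare a unipotent block with a block of the normaliser of its pair. That comparison needs $e=1$ and the defect group to be $Z(\bL)^F_\ell$. For characters of height zero we remove both restrictions, and we keep track of all automorphisms. The notation is explained in Sections~\ref{sec:gen} and~\ref{sec:DL}.

\begin{theorem}\label{thm:bij}
Let $\bG$ be simple and simply connected, with a Frobenius morphism $F$ over $\mathbb F_q$ such that $G=\bG^F$ is quasi-simple. Let $\ell\nmid q$ be odd and let $e$ be the order of $q$ modulo $\ell$. Let $\bL$ be an $e$-split Levi subgroup, $Z=Z^\circ(\bL)^F_\ell$, $N=N_G(\bL)$, and let $f$ be a block of $\bL^F$. Suppose that
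\begin{equation}\tag{H}
C^\circ_{\bG}(Z)=\bL,\qquad C_G(Z)=\bL^F,\qquad f\text{ has defect group }Z .
\end{equation}
Put $b=f^G$, $b'=f^N$ and $\Gamma=\Aut(G)_{Z,b'}$. Then there is a $\Gamma$-equivariant bijection $\Omega:\Irr_0(b)\to\Irr_0(b')$ such that
\[(G\rtimes\Gamma_\chi,\,G,\,\chi)\ \geq_b\ (N\rtimes\Gamma_\chi,\,N,\,\Omega(\chi))\qquad\text{for all }\chi\in\Irr_0(b).\]
\end{theorem}

Bijections of this kind, refining those of Brou\'e, Malle and Michel \cite{BMM}, were proposed by Rossi \cite{Ro}. The varieties and braid group actions that we use go back to Brou\'e--Michel \cite{BM} and Digne--Michel \cite{DM2}. We need their cohomology groups to be disjoint. For varieties attached to tori, see \cite{BDuR} for the full twist and Eteve \cite{Et} for its roots. We give a direct proof which allows Levi subgroups. The passage from local systems to representations of $N$ adapts an argument of Losev \cite{Lo} for the KZ functor of \cite{GGOR}.

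Section~\ref{sec:gen} collects general results. Section~\ref{sec:DL} introduces the varieties and proves disjointness, and Section~\ref{sec:mon} shows that their monodromy is irreducible. Theorem~\ref{thm:bij} is proved in Section~\ref{sec:bij} and applied to quasi-isolated blocks in Section~\ref{sec:qi}. The proof of Theorem~\ref{thm:main} is in Section~\ref{sec:proof}. It uses the classification of finite simple groups and earlier verifications of the inductive condition, including Breuer's computations for finitely many groups, which we quote.

\section{GENERAL RESULTS ON THE INDUCTIVE CONDITION}\label{sec:gen}

Until Section~\ref{sec:proof} the prime $\ell$ is odd, and $(K,\cO,k)$ is an $\ell$-modular system with $K$ a large enough finite extension of $\mathbb Q_\ell$. We identify $\overline{\mathbb Q}_\ell$ with $\C$ and write $\equiv$ for congruence modulo the maximal ideal of its ring of integers. Subscripts on groups denote stabilisers.

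\subsection{Block isomorphisms.}
Let $G\unlhd A=GH$ and $N=G\cap H$. Let $\chi\in\Irr(G)$ be $A$-invariant and $\psi\in\Irr(N)$ be $H$-invariant, and assume $C_A(D)\leq H$ for a defect group $D$ of the block of $\psi$. We write $(A,G,\chi)\geq_b(H,N,\psi)$, or $\chi\geq_b\psi$, if there are projective representations $\cP$ of $A$ and $\cP'$ of $H$ associated with $\chi$ and $\psi$, having the same factor set on $A/G=H/N$, with roots of unity as values, such that
\begin{enumerate}
\item[(B1)] $\cP(x)$ and $\cP'(x)$ are the same scalar for every $x\in C_A(G)$;
\item[(B2)] the scalars $\cP(\fc^+)$ and $\cP'((\fc\cap H)^+)$ are congruent for every $G$-orbit $\fc$ in $A$.
\end{enumerate}
Here $\fc^+$ is the sum of the elements of $\fc$; see \cite[Section 4]{NS} and \cite{Sp2}. Either one of $\cP,\cP'$ may be prescribed, so the relation is transitive. By the min-max theorem, $\cP(\fc^+)\equiv0$ unless $\fc$ meets the centraliser of a defect group of the block of $\chi$. Applying this to $\cP'$, we see that if $Z\leq N$ is a normal $\ell$-subgroup of $H$ with $C_A(Z)\le H$, then $\fc\cap H$ may be replaced by $\fc\cap C_A(Z)$ in (B2).

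A block $b$ of a quasi-simple group $G$, with defect group $D$ and Brauer correspondent $c$, is \textit{AM-good} if, for $\Gamma=\Aut(G)_{b,D}$, there is a $\Gamma$-equivariant bijection $\Omega:\Irr_0(b)\to\Irr_0(c)$ with $(G\rtimes\Gamma_\chi,G,\chi)\geq_b(N_G(D)\rtimes\Gamma_\chi,N_G(D),\Omega(\chi))$. One may replace $\Gamma$ by any subgroup with the same image in $\Out(G)$ \cite{Sp2}. A simple group is \textit{AM-good} if all $\ell$-blocks of its universal covering group are.

\begin{theorem}[{\cite[Theorem C]{Sp1}, \cite[Theorem 7.1]{NS}}]\label{thm:red}
Let $N\unlhd H$ be finite groups such that all non-abelian simple groups involved in $N$ are AM-good. Let $b$ be a block of $N$ with defect group $D$ and Brauer correspondent $c$. Then there is an $N_H(D)_b$-equivariant bijection $\Omega:\Irr_0(b)\to\Irr_0(c)$ with $(H_\psi,N,\psi)\geq_b(N_H(D)_\psi,N_N(D),\Omega(\psi))$.
\end{theorem}

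\begin{lemma}\label{lem:twist}
Let $Z\leq N$ be a normal $\ell$-subgroup of $H$ with $C_A(Z)\leq H$, and let $GC_A(G)\leq A_0\unlhd A$ with $A/A_0$ cyclic. If $\cP,\cP'$ satisfy the conditions above, with (B2) required only for $\fc\subseteq A_0$, then $\chi\geq_b\psi$.
\end{lemma}

\begin{proof}
The sums $\fc^+$ span the centraliser of $G$ in the twisted group algebra of $A$ over $\overline{\mathbb F}_\ell$, and this centraliser is graded by $A/A_0$. The reductions of $\cP$ and $\cP'\circ\br_Z$ are algebra homomorphisms $\omega,\omega'$ from it to $\overline{\mathbb F}_\ell$ which agree on the identity component. Let $m=|A/A_0|$ and let $u,v$ be homogeneous of the same degree. Evaluating at $u^m$ and $vu^{m-1}$ shows that $\omega(u)\ne0$ if and only if $\omega'(u)\neq0$, and that $\omega(u)/\omega'(u)$ then depends only on the degree. These ratios form a character of a subgroup of $A/A_0$. Extend it to $A/A_0$, lift it to characteristic zero, and multiply $\cP'$ by the lift.
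\end{proof}

\subsection{Characters of height zero.}

\begin{lemma}\label{lem:height}
Let $b$ be a block of $G$ and $(Z,f)$ a $b$-Brauer pair such that $Z$ is abelian and is a defect group of $f$. Let $j\in(\cO G)^Z$ be an idempotent such that $\br_Z(j)$ is primitive in $kC_G(Z)f$. Then $\chi\in\Irr(b)$ has height zero if and only if $\chi(j)\not\equiv0$.
\end{lemma}

\begin{proof}
Let $u\in(\cO G)^D$ be a source idempotent for a maximal Brauer pair containing $(Z,f)$. Then $b=\mathrm{Tr}_D^G(a)$ with $a$ in the ideal of $(\cO G)^D$ generated by $u$. As $u(\cO G)^Du$ is local, $\chi(1)/|G:D|=\chi(a)\equiv\gamma\chi(u)$ with $\gamma$ independent of $\chi$. Decompose $u$ and $j$ into primitive idempotents of $(\cO G)^Z$. On those killed by $\br_Z$ we have $\chi\equiv0$. The others are all conjugate, because $kC_G(Z)f$ has one simple module. So $\chi(1)/|G:D|\equiv\gamma'\chi(j)$ for a constant $\gamma'$, and $\gamma'\not\equiv0$ since $\Irr_0(b)\ne\emptyset$.
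\end{proof}

\section{DELIGNE--LUSZTIG VARIETIES ATTACHED TO EIGENVECTORS}\label{sec:DL}

Let $\bG$ be a connected reductive group over $\overline{\mathbb F}_p$, $p\ne\ell$, with a Frobenius morphism $F$ over $\mathbb F_q$. We write $G=\bG^F$, $L=\bL^F$, and so on. Fix $e\geq1$ and put $\beta=2\pi/e$. An \textit{$e$-split} Levi subgroup is the centraliser of a $\Phi_e$-torus. Cohomology has coefficients in $\overline{\mathbb Q}_\ell$ unless stated otherwise, and functors on sheaves are derived.

\subsection{The family.}
On the cocharacter group $X_*(\bT)$ of an $F$-stable torus, $F$ acts as $q\phi$ with $\phi$ of finite order. For $\bT$ maximal and $v\in X_*(\bT)\otimes\mathbb R$, let $\bP(v)\supseteq\bT$ be the parabolic subgroup with roots $\{\alpha:\alpha(v)\geq0\}$. Then $F(\bP(v))=\bP(\phi v)$.

By an \textit{eigenvector} of $\bG$ we mean an element $\xi\in X_*(\bT)\otimes\C$, for some $F$-stable maximal torus $\bT$, with $\phi\xi=\exp(\mathrm i\beta)\xi$. The roots vanishing on $\xi$ define an $F$-stable Levi subgroup $\bL_\xi$. Put
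\[\xi(t)=\mathrm{Re}(\exp(\mathrm it)\xi),\qquad\text{so that}\qquad\xi(t+\beta)=\phi\,\xi(t).\]
Call $t\in\mathbb R$ \textit{singular} if a root outside $\bL_\xi$ vanishes on $\xi(t)$. A \textit{subdivision} is a sequence of non-singular times $t_0<\dots<t_n=t_0+\beta$ with $t_{i+1}-t_i<\pi$. Write $\bP_i=\bP(\xi(t_i))=\bL_\xi\bU_i$ and
\[Y_\xi=\{(g_i\bU_i)_{0\le i<n}\ :\ g_i^{-1}g_{i+1}\in\bU_i\bU_{i+1}\},\qquad\text{where }g_n=F(g_0).\]
This is the usual Deligne--Lusztig variety of $\prod_{i<n}\bP_i$ in $\bG^n$, for the endomorphism $(g_i)\mapsto(g_{i+1})$, a power of which is a Frobenius morphism. The group $G$ acts on the left and $L_\xi$ on the right. We write ${}^*R_\xi$ for the associated Lusztig restriction.

For an $e$-split Levi subgroup $\bL$, let $V$ be the $\exp(\mathrm i\beta)$-eigenspace of $\phi$ on $X_*(Z^\circ(\bL))\otimes\C$, and let $V^\circ=\{\xi\in V:\bL_\xi=\bL\}$. This is the complement of a finite set $\Sigma$ of hyperplanes. Put $N=N_G(\bL)$.

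\begin{lemma}\label{lem:family}
\begin{enumerate}[(a)]
\item Up to canonical universal homeomorphisms, $Y_\xi$ is independent of the subdivision, and the $Y_\xi$ form a locally constant family over $V^\circ$.
\item Let $\xi_0$ be an eigenvector and $\bM=\bL_{\xi_0}$. For eigenvectors $\xi$ close to $\xi_0$ we have $Y_\xi\cong Y_{\xi_0}\times_MY_\xi^{\bM}$, compatibly with the identifications in (a).
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_{i+1}-t_{i-1}<\pi$, each root changes sign at most once on this interval. Hence $\bU_i=(\bU_{i-1}\cap\bU_i)(\bU_i\cap\bU_{i+1})$ and $\bU_{i-1}\cap\bU_{i+1}\subseteq\bU_i$. The admissible triples of cosets with indices $i-1,i,i+1$ therefore form the homogeneous space $\bG/(\bU_{i-1}\cap\bU_{i+1})$, and omitting $t_i$ gives an isomorphism. Passing to $t_1<\dots<t_1+\beta$ replaces $g_0$ by $F(g_0)$, which is a universal homeomorphism. Any two subdivisions are related by these moves, through the union of their periodic extensions. The resulting identifications are mutually compatible, since on points they only omit or insert members of an $F$-periodic sequence of cosets. They depend only on the groups $\bP_i$, which are locally constant in $\xi\in V^\circ$. This proves (a).

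For (b), use times which are non-singular for both vectors. Then $\bP(\xi(t_i))\subseteq\bP(\xi_0(t_i))$, and multiplication of cosets is the usual transitivity isomorphism \cite[11.5]{DM}. It commutes with both moves.
\end{proof}

\subsection{Two lemmas on parabolic subgroups.}

\begin{lemma}\label{lem:inter}
Let $\bP_1,\bP_2,\bQ$ be parabolic subgroups containing $\bT$, where $\bP_1,\bP_2$ have the same Levi subgroup containing $\bT$. Then $\bP_1\bP_2\cap\bQ=(\bP_1\cap\bQ)(\bP_2\cap\bQ)$.
\end{lemma}

\begin{proof}
Write $\bQ=\bP(\nu)$ with $\nu\in X_*(\bT)$. The variety $\bP_1\bP_2\cong(\bU_1\cap\bU_2^-)\times\bP_2$ is closed in the big cell $\bU_2^-\bP_2$. That cell is the non-vanishing locus of a function invariant under conjugation by $\bT$. So for $g\in\bP_1\bP_2\cap\bQ$, the limit of $\nu(t)g\nu(t)^{-1}$ as $t\to0$ lies in $\bP_1\bP_2$. Both factors of $g$ then have limits, and so lie in $\bQ$.
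\end{proof}

Fix an inner product on $X_*(\bT)\otimes\mathbb R$ invariant under the Weyl group and $\phi$. For arbitrary $\xi,\eta\in X_*(\bT)\otimes\C$ the Wronskian
\[\Wr(\xi,\eta)=\langle\xi'(t),\eta(t)\rangle-\langle\xi(t),\eta'(t)\rangle\]
is independent of $t$. Let $W_\xi$ be the stabiliser of $\xi$ in the Weyl group.

\begin{lemma}\label{lem:wr}
Let $\tau$ be non-singular for $\eta$. Put $\bQ=\bP(\eta(\tau))$ and $\bP_\pm=\bP(\xi(\tau\pm\epsilon))$ for small $\epsilon>0$. If $w\in N_\bG(\bT)$ and $\bP_-\bP_+\cap\bQ w\ne\emptyset$, then $\Wr(\xi,w^{-1}\eta)\leq\Wr(\xi,\eta)$. If equality holds, then $w\bT\in W_\eta W_\xi$.
\end{lemma}

\begin{proof}
Let $x,x',y,y'$ be the values and derivatives of $\xi,\eta$ at $\tau$, so $\bP_\pm=\bP(x\pm\epsilon x')\subseteq\bP(x)$. By the Bruhat decomposition $w\bT\in W_yW_x=W_\eta W_x$. Hence $\langle x,w^{-1}y\rangle=\langle x,y\rangle$ and $\langle x,w^{-1}y'\rangle=\langle x,y'\rangle$.

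By hypothesis, the orbit $O=\bP_-\bQ/\bQ$ meets the $\bP_+$-orbit of $w^{-1}\bQ$. Contract a common point by a cocharacter defining $\bP_+$. Its limit lies in $\overline O\cap\bL_\xi w^{-1}\bQ/\bQ$, so $w^{-1}\bQ\in\overline O$. Put $v=x-\epsilon x'$ and choose positive roots for which $v$ is dominant. Descending in the Bruhat order adds positive multiples of positive coroots to a conjugate of $y$. Therefore $\langle v,w^{-1}y\rangle\geq\langle v,y\rangle$, with equality only if $w^{-1}y\in W_vy=W_\xi y$. So $\langle x',w^{-1}y\rangle\leq\langle x',y\rangle$, and both assertions follow.
\end{proof}

\subsection{Disjointness.}
Put $I_\xi=R\Gamma(Y_\xi)\otimes_{L_\xi}-$. Call $\lambda\in\Irr(L)$ \textit{strongly cuspidal} if it occurs in no $H^i(Y_\theta^\bL)$, where $\theta$ runs over the eigenvectors of $\bL$ with $\bL_\theta\neq\bL$.

\begin{proposition}\label{prop:mackey}
Let $\xi$ be an eigenvector, $\bL=\bL_\xi$, and $\lambda,\mu\in\Irr(L)$ with $\lambda$ strongly cuspidal. Then $\Hom(I_\xi\lambda,I_\xi\mu[i])$ is zero for $i\ne0$, and has dimension $|\{g\in N/L:{}^g\mu=\lambda\}|$ for $i=0$.
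\end{proposition}

\begin{proof}
Let $\eta=\exp(\mathrm i\epsilon)\xi$, with $\epsilon$ chosen so that $\xi$ and $\eta$ have no common singular time. By Lemma~\ref{lem:family}, $I_\eta\cong I_\xi$. Choose a subdivision for both vectors such that each interval $(t_i,t_{i+1})$ contains at most one time $\tau_i$ singular for either. If there is none, choose $\tau_i$ freely. Put $\bQ_i=\bP(\eta(t_i))$. Call $i$ an \textit{$\eta$-step} if $\tau_i$ is singular for $\eta$; then $\bP_i=\bP_{i+1}$. Otherwise call it a \textit{$\xi$-step}; then $\bQ_i=\bQ_{i+1}$.

Write $\sG=\bG^n$, $\sL=\bL^n$, $\sP=\prod\bP_i$ and $\sQ=\prod\bQ_i$. We denote the endomorphism of $\sG$ again by $F$, and images under it by a prime. Let $d=\dim Y_\xi=\dim Y_\eta$.

\medskip\noindent\textit{Step 1: a filtration.}
All quotient stacks are taken for the action $g\mapsto hgF(h)^{-1}$. By Lang's theorem $[\sG/\sG]=BG$ and $[\sL/\sL]=BL$. We have maps
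\[[\sL/\sL]\xleftarrow{\ \rho\ }[\sP\sP'/\sP]\xrightarrow{\ j\ }[\sG/\sP]\xrightarrow{\ \varpi\ }[\sG/\sG],\]
where $\rho$ is the projection along the two unipotent radicals. It is smooth of relative dimension $d$, and $\varpi$ is proper. Now $I_\xi=\varpi_*j_*\rho^*$, with left adjoint $J=\rho_!(\varpi j)^*[2d]$. Similarly $I_\eta\mu=\varpi_*\cF$, with $\cF=j_*\rho^*\mu$ on $[\sG/\sQ]$.

Apply proper base change and stratify $\sG/\sQ$ by $\sP$-orbits. This makes $JI_\eta\mu$ an iterated extension of objects $\Phi_h(\cF)$, for $h\in\sP\backslash\sG/\sQ$, defined as follows. Let $\cF^h$ be the pullback of $\cF$ under $g\mapsto h^{-1}gF(h)$ and let $\sH=\sP\cap h\sQ h^{-1}$. Then $\Phi_h(\cF)$ is the $!$-direct image of $\cF^h[2d]$ under $[\sP\sP'/\sH]\to[\sL/\sL]$.

Distinct elements of $N/L$ lie in distinct double cosets. It suffices to show that $\Phi_g(\cF)\cong{}^g\mu$ for $g\in N$, and that $R\Hom(\lambda,\Phi_h(\cF))=0$ if $\sP h\sQ$ does not meet $N$.

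\medskip\noindent\textit{Step 2: the terms with $g\in N$.}
Replacing $\eta,\mu$ by $g\eta,{}^g\mu$, we may take $g=1$. The support of $\cF$ lies in $\prod\mathbf R_i$, where $\mathbf R_i=\bP(\eta(\tau_i))$. We have
\[\bP_i\bP_{i+1}\cap\mathbf R_i=(\bP_i\cap\bQ_i)(\bP_{i+1}\cap\bQ_{i+1}).\]
At a $\xi$-step this is Lemma~\ref{lem:inter}. At an $\eta$-step it holds because each root of $\mathbf R_i$ is a root of $\bQ_i$ or $\bQ_{i+1}$. So on $\sP\sP'$ the complex $\cF$ is $\rho^*\mu$ on the closed subset $\sH\sH'\subseteq\sQ\sQ'$, and zero elsewhere. Both $\sH\sH'\to\sL$ and $\sH\to\sL$ have affine spaces as fibres. Hence $\Phi_1(\cF)=\mu[2d-2d']$, where $d'=\dim\sH\sH'-\dim\sH$.

The number $d'$ counts the roots which enter $\bP_i\cap\bQ_i$ as $i$ runs from $0$ to $n$. Each time $\xi(t)$ or $\eta(t)$ crosses the kernel of a pair $\pm\alpha$, exactly one root enters or leaves. There are $2d$ crossings. As many roots enter as leave, since $\bP_n\cap\bQ_n=F(\bP_0\cap\bQ_0)$. Thus $d'=d$.

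\medskip\noindent\textit{Step 3: reduction to a Borel subgroup.}
By \cite[7.7]{DL}, $\mu$ is a direct summand of a shift of the complex induced from a character $\vartheta$ of $\bT^F$, for some $F$-stable maximal torus $\sT=\bT^n$ of $\sL$ and some Borel subgroup of $\sL$ containing it. Let $\sB$ be the preimage of this Borel subgroup in $\sQ$. By smooth base change, $\cF$ is a summand of a shift of the direct image of $j_*\rho^*\vartheta$ under the proper map $[\sG/\sB]\to[\sG/\sQ]$. After stratifying $\sG/\sB$ by $\sP$-orbits, we may therefore replace $(\sQ,\mu)$ by $(\sB,\vartheta)$ in the definitions of $\cF$, $\sH$ and $\Phi_h$. We still assume $\sP h\sQ\cap N=\emptyset$.

Suppose that $h\sT h^{-1}$ is an $F$-stable torus of $\sL$. The complex underlying $\cF^h$ is an external product of complexes $\cF_i$ on $\bG$. Each $\cF_i$ is the $*$-extension of a Kummer local system from a translate $\mathcal B_i$ of a Bruhat cell, where $\prod\mathcal B_i=h\sB\sB'F(h)^{-1}$. Thus
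\[\cA:=\rho_!(\cF^h|_{\sP\sP'})=\boxtimes_i\,\cA_i,\qquad\cA_i=\rho_!(\cF_i|_{\bP_i\bP_{i+1}}).\]
At an $\eta$-step, $\cF_i$ is equivariant under conjugation by a sufficiently divisible cocharacter of $Z^\circ(\bL)$ defining $\bP_i$. Braden's theorem (\cite[Theorem 1]{Bra}, \cite[Theorem B]{Rz}) then gives
\begin{equation}\label{eq:braden}
\cA_i\cong(\bP_i^-\to\bL)_*\,(\bP_i^-\hookrightarrow\bG)^!\,\cF_i ,
\end{equation}
where $\bP_i^-$ is the opposite parabolic subgroup. By base change, this is a $*$-direct image from $\mathcal B_i\cap\bP_i^-$.

Assume from now on that $\Phi_h(\cF)\neq0$, so that $\cA\ne0$. Then $\mathcal B_i$ meets $\bP_i\bP_{i+1}$ at every $\xi$-step and meets $\bP_i^-$ at every $\eta$-step.

\medskip\noindent\textit{Step 4: the Wronskian.}
Choose the representative $h=(h_i)$ in $N_\sG(\sT)$. Put $h_n=F(h_0)$, $\eta_i=h_i\eta$ and $w_i=h_ih_{i+1}^{-1}$. Then $\eta_{i+1}=w_i^{-1}\eta_i$ and
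\[\mathcal B_i\subseteq\bP(\eta_i(t_i))\,\bP(\eta_i(t_{i+1}))\,w_i .\]
At a $\xi$-step, Lemma~\ref{lem:wr} gives $\Wr(\xi,\eta_{i+1})\leq\Wr(\xi,\eta_i)$. At an $\eta$-step, apply it to $(\eta_i,-\xi,w_i^{-1})$. This gives $\Wr(\eta_i,-w_i\xi)\leq\Wr(\eta_i,-\xi)$, which is the same inequality. In both cases equality forces $w_i\bT\in W_{\eta_i}W_\xi$. But $\eta_n(t+\beta)=\phi\,\eta_0(t)$, so $\Wr(\xi,\eta_n)=\Wr(\xi,\eta_0)$, and equality holds at every step.

Consequently $hF(h)^{-1}=ml$, with $m\in h\sL h^{-1}$ and $l\in N_\sL(\sT)$. Choose $c\in\sL$ with $c^{-1}F(c)=l$, and replace $h$ by $ch$. Then $h\sT h^{-1}$ is still an $F$-stable torus of $\sL$, and now $F(h)^{-1}h\in\sL$. So $h\in g\sL$ with $g\in G$, and $g\notin N$ by assumption. Thus $\theta=g\eta$ is an eigenvector of $\bL$ with Levi subgroup $\bL\cap g\bL g^{-1}\neq\bL$.

\medskip\noindent\textit{Step 5: the remaining terms.}
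Let $\sQ_0=\sL\cap g\sQ g^{-1}$. We claim that $\cA$ is a $*$-extension from $\sQ_0\sQ_0'$. By Lemma~\ref{lem:inter}, at a $\xi$-step $\cA_i$ is supported on the $i$-th factor of $\sQ_0\sQ_0'$, which is closed. At an $\eta$-step the same lemma shows that $\mathcal B_i\cap\bP_i^-$ maps into that factor, and \eqref{eq:braden} applies. This proves the claim.

Moreover $\cF^h$, and hence $\cA$, is equivariant under left and right translation by the unipotent radicals of $\sQ_0$ and $\sQ_0'$. So $\cA$ has the form $j_*\rho^*(-)$ relative to $\sQ_0\subseteq\sL$. This property says that two adjunction maps are isomorphisms, so it also holds on the stack $[\sL/\sH]$. The map $[\sL/\sH]\to[\sL/\sQ_0]$ is a gerbe under a connected unipotent group followed by a proper map. By smooth base change, $\Phi_h(\cF)\cong I_\theta^\bL(\kappa)$ for some complex $\kappa$. As $\lambda$ is strongly cuspidal, $R\Hom(\lambda,\Phi_h(\cF))=0$.
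\end{proof}

\begin{theorem}\label{thm:disj}
Let $\bL=\bL_\xi$ and $\lambda,\mu\in\Irr(L)$. Suppose that ${}^*R_\theta\lambda=0$ for all eigenvectors $\theta$ of $\bL$ with $\bL_\theta\neq\bL$. Then the $G$-modules $H^i_c(Y_\xi)\otimes_L\lambda$ and $H^j_c(Y_\xi)\otimes_L\mu$ are disjoint for $i\neq j$, and
\[\dim\Hom_G\big(H_c^*(Y_\xi)\otimes_L\lambda,\ H_c^*(Y_\xi)\otimes_L\mu\big)=|\{g\in N/L:{}^g\mu=\lambda\}|,\]
where $H_c^*$ denotes the direct sum of the cohomology groups.
\end{theorem}

\begin{proof}
The virtual representations on $H^*$ and $H^*_c$ agree, so by Poincar\'e duality and Proposition~\ref{prop:mackey} it suffices to show that the hypothesis makes $\lambda$, and likewise $\overline\lambda$, strongly cuspidal. If not, $\lambda$ occurs in the cohomology of some $I_\theta^\bL\kappa$, with $\kappa$ irreducible and $\bL_\theta\ne\bL$ of minimal dimension. By Lemma~\ref{lem:family}(b), $\kappa$ is strongly cuspidal. By Proposition~\ref{prop:mackey} for $\bL$, the character $\lambda$ occurs in only one degree. Hence ${}^*R_\theta\lambda\ne0$, a contradiction.
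\end{proof}

\section{MONODROMY}\label{sec:mon}

From now on $e$ is the order of $q$ modulo $\ell$. In this section $\bG$ is any connected reductive group, $\bL$ is $e$-split, $Z=Z^\circ(\bL)^F_\ell$, and $f$ is a block of $\cO L$ satisfying (H). In particular $N=N_G(Z)$.

\subsection{The block $f$.}
As $Z$ is central in $L$, the algebra $\cO Lf$ is a matrix algebra over $\cO Z$. Fix a primitive idempotent $\iota$ in it. The characters of $f$ are the $\lambda_\omega$, for $\omega\in\Irr(Z)$, afforded by $KL\iota\otimes_Z\omega$. They satisfy $\lambda_\omega=h_\omega\lambda_1$, where $h_\omega(x)=\omega(x_\ell)$ if $x_\ell\in Z$, and $h_\omega(x)=0$ otherwise. Let $\Lambda$ be the set of $N$-conjugates of these characters.

\begin{lemma}\label{lem:cusp}
Every $\lambda\in\Lambda$ satisfies the hypothesis of Theorem~\ref{thm:disj}.
\end{lemma}

\begin{proof}
Let $\bK=\bL_\theta\ne\bL$. Then $\Phi_e(q)$ divides $|Z^\circ(\bK)^F:Z^\circ(\bL)^F|$, so there is an $\ell$-element $z\in Z(\bK)^F\setminus Z$. Every block meets an $\ell'$-Lusztig series, and Lusztig restriction preserves these series \cite{CE04}. Characters in such series are trivial on central $\ell$-elements. So $\lambda_1$ lies in such a series, and ${}^*R_\theta\lambda_1$ is invariant under translation by $z$. By \cite[12.6]{DM}, ${}^*R_\theta\lambda_\omega=h_\omega\,{}^*R_\theta\lambda_1$. Taking $\omega=1$ shows that ${}^*R_\theta\lambda_1$ vanishes at $x$ or at $xz$, for every $x\in\bK^F$. Hence it is zero, and so is ${}^*R_\theta\lambda_\omega$.
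\end{proof}

Let $\bS$ be the maximal $\Phi_e$-torus of $Z^\circ(\bL)$. Let $X\subseteq X_*(\bS)\otimes\Z_\ell$ be the eigenlattice of $\phi$ for the $e$-th root of unity congruent to $q^{-1}$. Then
\begin{equation}\label{eq:X}
X/(q^e-1)X\cong\bS^F_\ell\leq Z .
\end{equation}
The eigenspaces of $\phi$ on $X_*(\bS)$ are Galois conjugate. So an automorphism of $\bS$ which commutes with $F$ and is trivial on $X$ is trivial. In particular $N/L$ acts faithfully on $X$, and similarly on $V$. As $\ell$ is odd, an automorphism of $X$ of finite order which is trivial modulo $\ell$ is trivial. Hence:
\begin{equation}\label{eq:triv}
\text{\parbox{.85\textwidth}{an algebraic automorphism of $\bG$ of finite order which commutes with $F$ and centralises $Z$ acts trivially on $V$.}}
\end{equation}

\subsection{A trace form.}
Fix $\xi\in V^\circ$. Rickard \cite{Ri} represents $R\Gamma_c(Y_\xi,\cO)$ by a bounded complex $C$ of $\ell$-permutation $(\cO G,\cO L)$-bimodules. It is functorial up to homotopy, and its Brauer quotients are the corresponding complexes of the fixed point varieties. By \cite[Section 3.A]{BDR}, an $\ell$-subgroup of $G\times L$ fixing a point of $Y_\xi$ is $(G\times1)$-conjugate into the diagonal $\Delta L$, and (H) gives $Y_\xi^{\Delta Z}=L$. Thus $C(\Delta Z)\simeq kL$. By Green's indecomposability theorem, we may take each term of $C\iota$ to be a direct sum of $(\cO G,\cO Z)$-bimodules
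\begin{equation}\label{eq:terms}
\cO Gj\otimes_{\cO R}\cO Z,\qquad R\leq Z,\quad j\in(\cO G)^R\text{ an idempotent}.
\end{equation}

Fix $\lambda=\lambda_\omega$ and put $W_\lambda=N_\lambda/L$. For $w\in W_\lambda$, call a $G$-linear chain endomorphism $T$ of $C\iota$ \textit{$w$-twisted} if $T(cz)=T(c)\,w(z)$ for $z\in Z$. It induces an endomorphism $T_\omega$ of $H^*_c(Y_\xi)\otimes_L\lambda$. Let $\tau(T_\omega)$ be its alternating trace divided by $|G:Z|$.

\begin{lemma}\label{lem:trace}
Let $T$ be $w$-twisted. Then $\tau(T_\omega)\in\cO$. If $w\neq1$, or if $w=1$ and $T$ vanishes on the cohomology of $(C\iota)(\Delta Z)$, then $\tau(T_\omega)\equiv0$. Also $\tau(1)\not\equiv0$.
\end{lemma}

\begin{proof}
We compute the trace on the terms of $C\iota\otimes_Z\omega$, using the diagonal components of $T$ for the decomposition \eqref{eq:terms}. A summand belonging to $R$ is relatively $R$-projective, so its endomorphisms have trace divisible by $|G:R|$. Summands with $R<Z$ therefore contribute $\equiv0$ to $\tau$.

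For $R=Z$ the component is right multiplication by some $t=\sum t_gg\in j\cO Gj$ with $zt=t\,w(z)$. If $e_\omega$ is the idempotent of $\omega$, its trace is that of right multiplication by $te_\omega$ on $KG$. So it contributes
\[\sum_{z\in Z}t_z\,\omega(z)\equiv\sum_{z\in Z}t_z .\]
The coefficients $t_z$ are constant on cosets of $[Z,w]$. For $w\ne1$ this group is non-trivial by (H), and the sum is $\equiv0$.

For $w=1$, the sum is the value at $\br_Z(t)$ of the trace form $y\mapsto\sum_{z\in Z}y_z$ on $kL$. The associated Lefschetz number on complexes of projective $kL$-modules is homotopy invariant, so it can be computed on $(C\iota)(\Delta Z)\simeq kL\iota$. This gives the second vanishing statement, and $\tau(1)\equiv\lambda(1)/|L:Z|\not\equiv0$.
\end{proof}

\subsection{Local systems.}
The group $G\times N$ acts on the family $(Y_\xi)$ by $y\mapsto gyn^{-1}$, which takes $Y_\xi$ to $Y_{n\xi}$. For $\chi\in\Irr(G)$, afforded by $S_\chi$, we therefore have an $N$-equivariant local system $E_\chi$ on $V^\circ$ with fibres
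\[(E_\chi)_\xi=\Hom_G(H_c^*(Y_\xi),S_\chi).\]
For $\lambda\in\Lambda$, let $\Irr(G,\lambda)$ be the set of constituents of $H^*_c(Y_\xi)\otimes_L\lambda$. By Theorem~\ref{thm:disj}, if $\chi\in\Irr(G,\lambda)$ then all $L$-constituents of $E_\chi$ are $N$-conjugate to $\lambda$. So these sets are disjoint for different $N$-orbits on $\Lambda$. Let $\mathcal E$ be their union.

\begin{proposition}\label{prop:irr}
Let $\lambda\in\Irr(f)$.
\begin{enumerate}[(a)]
\item The equivariant local systems $E_\chi$, for $\chi\in\Irr(G,\lambda)$, are irreducible and pairwise non-isomorphic, and $\sum_\chi(\rk E_\chi)^2=\sum_{\psi\in\Irr(N\mid\lambda)}\psi(1)^2$.
\item If a bimodule endomorphism of $C$ vanishes on the cohomology of $C(\Delta Z)$, then its eigenvalues on $H_c^*(Y_\xi)\otimes_L\lambda$ are $\equiv0$.
\item For every $\chi\in\Irr(G)$ we have $\chi(\iota)\equiv\pm\dim\iota(E_\chi)_\xi$.
\end{enumerate}
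\end{proposition}

\begin{proof}
Let $n\in N_\lambda$ have image $w$. Compose the action of $n$ with transport along a path from $n\xi$ to $\xi$, and with right multiplication by a unit of $\cO L$ conjugating ${}^n\iota$ to $\iota$. This gives a $w$-twisted homotopy equivalence of $C\iota$. Let $T_w$ be the induced element of $B=\End_G(H_c^*(Y_\xi)\otimes_L\lambda)$, with $T_1=1$. By Lemma~\ref{lem:trace}, the matrix $(\tau(T_vT_w^{-1}))_{v,w}$ is congruent to an invertible diagonal matrix. Since $\dim B=|W_\lambda|$ by Theorem~\ref{thm:disj}, the $T_w$ form a basis of $B$. Pairing with the $T_w^{-1}$ shows that they also form an $\cO$-basis of the ring $B_\cO$ spanned by all the operators $T_\omega$.

(a) The equivariant fundamental group of $V^\circ$ contains $L$ as a normal subgroup. The stabiliser of $\lambda$ in it acts projectively on the multiplicity space $\Hom_G(H_c^*(Y_\xi)\otimes_L\lambda,S_\chi)$, through elements of $B$ which include the $T_w$. These spaces are the distinct simple $B$-modules, so the first assertion follows from Clifford theory. Both sums equal $|N:N_\lambda|^2\lambda(1)^2|W_\lambda|$.

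(b) For such an endomorphism $T$, Lemma~\ref{lem:trace} gives $\tau(T_\omega T_w^{-1})\equiv0$ for all $w$. So $T_\omega\in J(\cO)B_\cO$.

(c) By \eqref{eq:terms}, the Euler characteristic of $\Hom_G(C\iota,S_\chi)$ is a signed sum of numbers $|Z:R|\chi(j)$. Modulo $\ell$ only $R=Z$ matters, and then $\chi(j)$ depends additively on the projective module $kL\br_Z(j)$. Since $(C\iota)(\Delta Z)\simeq kL\iota$, the Euler characteristic is $\equiv\chi(\iota)$. By Theorem~\ref{thm:disj} the cohomology lies in a single degree.
\end{proof}

\section{THE CHARACTER CORRESPONDENCE}\label{sec:bij}

We now assume the hypotheses of Theorem~\ref{thm:bij}. The bijective endomorphisms of $\bG$ commuting with $F$ generate a group whose quotient by $\langle F\rangle$ is $\Aut(G)$ \cite[Section 2.5]{GLS}. The algebraic automorphisms form a finite normal subgroup of it, with infinite cyclic quotient. Let $\widetilde\Gamma$ be the preimage of $\Gamma$, and put $\widetilde H=N\rtimes\widetilde\Gamma$. This group stabilises $\bL$ and $\Lambda$, and acts linearly on $V$. Each $x\in\widetilde H$ induces isomorphisms $x_*:H_c^*(Y_\xi)\to H_c^*(Y_{x\xi})$, compatible with transport.

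\subsection{Local monodromy.}
For $\sigma\in\Sigma$, let $\alpha_\sigma$ be a linear form with kernel $\sigma$, and let $N_\sigma$ be the \textit{pointwise} stabiliser of $\sigma$ in $N$. The group $N_\sigma/L$ is cyclic and acts faithfully on $V/\sigma$.

\begin{lemma}\label{lem:local}
There are elements $a_\sigma\in Z(\C N_\sigma)$, with $xa_\sigma x^{-1}=a_{x\sigma}$ for $x\in\widetilde H$, which have the following property. For each $\chi\in\mathcal E$, near a general point of $\sigma$, the flat bundle of $E_\chi$ is $N_\sigma$-equivariantly a trivial bundle, with fibre an $N_\sigma$-module and connection $\mathrm d+a_\sigma\,\mathrm d\alpha_\sigma/\alpha_\sigma$.
\end{lemma}

\begin{proof}
Let $\xi_0\in\sigma$ be general and $\bM=\bL_{\xi_0}$. Then $N_\sigma=N_M(\bL)$, and (H) holds in $\bM$. By Lemma~\ref{lem:family}(b), near $\xi_0$ the system $E_\chi$ is a direct sum of systems $E^\bM_\zeta$ with $\zeta\in\Irr(M,\lambda)$, $\lambda\in\Lambda$.

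Fix $\lambda$ and put $r=|(N_\sigma)_\lambda:L|$. The $N_\sigma$-equivariant fundamental group of $V\setminus\sigma$ is an extension of $\Z$ by $L$. By Clifford theory, its irreducible representations over $\lambda$ contain $\lambda$ once, and they form a torsor under $\C^\times$. By Proposition~\ref{prop:irr}(a) for $\bM$, the $E_\zeta^\bM$ are $r$ distinct points of this torsor. For $\rho\in\Irr(N_\sigma\mid\lambda)$, let $E(\rho,c)$ be the trivial bundle with fibre $\rho$ and connection $\mathrm d+c\,\mathrm d\alpha_\sigma/\alpha_\sigma$. The $E(\rho,0)$ are also $r$ distinct points, and for fixed $\rho$ the $E(\rho,c)$ exhaust the torsor.

The stabiliser of $(\sigma,\lambda)$ in $\widetilde H$ preserves the orientation of $V/\sigma$, so it acts on the torsor by translations. It preserves both sets of $r$ points, and its image acts freely on each. So there is an equivariant bijection $\rho\mapsto\zeta(\rho)$ between them. Choose $c(\sigma,\rho)\in\C$ with $E(\rho,c(\sigma,\rho))\cong E^\bM_{\zeta(\rho)}$. Making these choices on orbit representatives, we may take $c$ to be $\widetilde H$-invariant. Put $a_\sigma=\sum_{\rho\in\Irr(N_\sigma\mid\Lambda)}c(\sigma,\rho)e_\rho$.
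\end{proof}

The trivial bundle in the lemma is a canonical extension of $E_\chi$ across the general points of $\sigma$. On the isotypic component of type $E^\bM_{\zeta(\rho)}$, it is the unique logarithmic extension with residue $c(\sigma,\rho)$.

\subsection{Dunkl operators.}
By \cite{De}, $E_\chi$ corresponds functorially to an algebraic vector bundle on $V^\circ$ with a regular flat connection $\nabla$. Let $\mathcal M^\circ_\chi$ be its module of sections, and let $\mathcal M_\chi$ consist of those which extend holomorphically to the extensions just described. Put $\delta=\prod\alpha_\sigma$.

By regularity, algebraic sections of the bundle and of its dual have finite pole order in these extensions. So $\mathcal M_\chi[\delta^{-1}]=\mathcal M_\chi^\circ$. Pairing with finitely many generators of the dual embeds $\mathcal M_\chi$ in some $(\delta^{-m}\C[V])^r$, so $\mathcal M_\chi$ is finitely generated over $\C[V]$.

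Let $\chi\in\mathcal E$. The loop $t\mapsto\exp(\mathrm it)\xi$ is central in the equivariant fundamental group, so it acts on $E_\chi$ by a scalar. After twisting by a complex power of $\delta$, the connection therefore descends to $V^\circ/\C^\times$. It follows that $\mathcal M_\chi$ is graded by the eigenvalues of $\nabla_{\mathrm{eu}}$, where $\mathrm{eu}$ is the Euler field. The degrees lie in one coset of $\Z$ and are bounded below. For $v\in V$ define
\[\mathcal D_v=\nabla_v-\sum_{\sigma\in\Sigma}\frac{\alpha_\sigma(v)}{\alpha_\sigma}\,a_\sigma,\]
where $a_\sigma$ acts on sections through the equivariant structure. Along $\sigma$ this action agrees with the action on fibres, so by Lemma~\ref{lem:local} the poles cancel. Thus $\mathcal D_v$ preserves $\mathcal M_\chi$ and lowers degrees by one. Call a homogeneous element of $\mathcal M_\chi$ \textit{primitive} if all the $\mathcal D_v$ kill it.

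\begin{proposition}\label{prop:dunkl}
For $\chi\in\mathcal E$ there is a largest degree containing non-zero primitive elements, and the primitive elements of that degree form an irreducible $N$-module $\Psi_\chi$. The map $\chi\mapsto\Psi_\chi$ is a bijection $\Irr(G,\lambda)\to\Irr(N\mid\lambda)$ for each $\lambda\in\Lambda$. Evaluation $\Psi_\chi\to(E_\chi)_\xi$ is an isomorphism for each $\xi\in V^\circ$.
\end{proposition}

\begin{proof}
For dual bases $(x_i),(v_i)$ we have $\sum x_i\mathcal D_{v_i}=\nabla_{\mathrm{eu}}-a$, where $a=\sum a_\sigma\in Z(\C N)$. So the degree of an irreducible $N$-module of primitive elements is the scalar by which $a$ acts on it, and only finitely many degrees occur. The lowest degree of $\mathcal M_\chi$ is one of them. Let $\Psi$ be such a module of the largest degree.

By a submodule we mean a graded subspace stable under $\C[V]$, $N$ and the $\mathcal D_v$. The lowest piece of a non-zero submodule is primitive, so it has degree at most $\deg\Psi$. Inverting $\delta$ in a non-zero submodule gives an $N$-stable subconnection, hence all of $\mathcal M_\chi^\circ$ by Proposition~\ref{prop:irr}(a). In particular any two non-zero submodules meet.

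For $x\in V^*$ and $n\in N_\sigma$ we have $nx-x\in\C\alpha_\sigma$, so $[\mathcal D_v,x]\in\C N$. Therefore $\C[V]\Psi$ is a submodule, and $\Psi$ maps onto every fibre of $E_\chi$. If $\Psi'$ is another choice, the lowest piece of $\C[V]\Psi\cap\C[V]\Psi'$ must be $\Psi\cap\Psi'$, so $\Psi=\Psi'$. This proves the first assertion, and shows that $\rk E_\chi\leq\dim\Psi_\chi$.

Suppose $\Psi_\chi\cong\Psi_{\chi'}$. Their degrees agree, and the graph of an isomorphism generates a submodule of $\mathcal M_\chi\oplus\mathcal M_{\chi'}$ over $\C[V]$. Its intersection with either summand lies in degrees above $\deg\Psi_\chi$, so is zero. Inverting $\delta$ gives the graph of an isomorphism $E_\chi\cong E_{\chi'}$, whence $\chi=\chi'$. We thus have an injection $\Irr(G,\lambda)\to\Irr(N\mid\lambda)$. By the sum of squares in Proposition~\ref{prop:irr}(a), it is a bijection and $\rk E_\chi=\dim\Psi_\chi$.
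\end{proof}

\subsection{Proof of Theorem~\ref{thm:bij}.}
By (H), $b'$ is the only block of $N$ covering $f$. Proposition~\ref{prop:dunkl} therefore gives a bijection $\Omega:\mathcal E\to\Irr(b')$. It is $\Gamma$-equivariant, because every step of its construction commutes with $\widetilde H$. Fix $\chi\in\mathcal E$. Put $\psi=\Omega(\chi)$, $A=G\rtimes\Gamma_\chi$ and $H=N\rtimes\Gamma_\chi$. Let $A_0$ be the subgroup of $G\rtimes\widetilde\Gamma_\chi$ acting by algebraic automorphisms. It embeds in $A$ as a normal subgroup containing $GC_A(G)$, and $A/A_0$ is cyclic.

\medskip\noindent\textit{The factor sets and (B1).}
Let $\cP$ be a projective representation of $A$ on $S_\chi$ associated with $\chi$, whose factor set has roots of unity as values. Let $x\in\widetilde H_\chi$ act on $E_\chi$ by
\[u\mapsto\cP(x)\circ u\circ x_*^{-1}.\]
This extends the action of $N$. It induces a projective representation $\cP'$ of $\widetilde H_\chi$ on $\Psi_\chi$, with the same factor set as $\cP$. Since $F$ centralises $N$, the operator $\cP'(F)$ is a scalar. After multiplying $\cP'$ by a character of the infinite cyclic group $\widetilde H_\chi/(\widetilde H_\chi\cap A_0)$, we have $\cP'(F)=1$. Then $\cP'$ descends to $H$. Elements of $C_A(G)$ act trivially on $\bG$, so (B1) holds.

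\medskip\noindent\textit{Condition (B2) on $A_0$.}
Let $x\in C_{A_0}(Z)$ and let $\fc$ be a $G$-orbit in $Gx$. Write $\fc^+=\kappa x$ and $(\fc\cap C_A(Z))^+=\kappa'x$, with $\kappa\in(\cO G)^Z$ and $\kappa'\in\cO L$. Let $\gamma$ and $\gamma'$ be the scalars $\cP(\kappa x)$ and $\cP'(\kappa'x)$. By \eqref{eq:triv}, $x$ fixes $\xi$, so it acts on $C$. Evaluation at $\xi$ identifies $\cP'(x)$ with the action of $x$ on $(E_\chi)_\xi$. Define
\[T:C\to C,\qquad T(c)=\kappa\,x_*(c)-c\,\kappa'.\]
As $\kappa x$ commutes with $G$ and $\kappa'x$ commutes with $L$, we have $T(gcl)=g\,T(c)\,x(l)$. On $C(\Delta Z)\simeq kL$ the map $T$ induces $y\mapsto\kappa'x(y)-y\kappa'$, which is zero. For $u\in(E_\chi)_\xi$,
\[u\circ T=\cP(\kappa)\circ u\circ x_*-\cP'(\kappa')u=(\gamma-\gamma')\,\cP'(x)^{-1}u .\]
If $m$ is the order of $x$, then $T^m$ is a bimodule endomorphism and $\cP'(x)^m$ is a root of unity. Proposition~\ref{prop:irr}(b) gives $\gamma\equiv\gamma'$.

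For $x=1$ this says that $\chi$ lies in $f^G=b$. Hence $Z$ lies in a defect group of the block of $\chi$. If an orbit $\fc\subseteq A_0$ does not meet $C_A(Z)$, both sides of (B2) are therefore $\equiv0$. So (B2) holds on $A_0$, and Lemma~\ref{lem:twist} gives $\chi\geq_b\psi$.

\medskip\noindent\textit{Heights.}
Apply Lemma~\ref{lem:height} to $G$ and to $N$, with $j=\iota$, and use Proposition~\ref{prop:irr}(c). If $\chi\in\Irr(b)\setminus\mathcal E$, then $\iota E_\chi=0$, so $\chi$ has positive height. If $\chi\in\mathcal E$, then $\chi(\iota)\equiv\pm\dim\iota\Psi_\chi=\pm\Omega(\chi)(\iota)$. Thus $\Omega$ restricts to a bijection $\Irr_0(b)\to\Irr_0(b')$. \qed

\section{QUASI-ISOLATED BLOCKS IN NON-DEFINING CHARACTERISTIC}\label{sec:qi}

Let $\bG,F,\ell,e$ be as in Theorem~\ref{thm:bij}, and let $\bG^*$ be the dual group. In types $A$ and $E_6$, let $\varepsilon=1$ if $G$ is untwisted and $\varepsilon=-1$ otherwise. Each block of $G$ belongs to a semisimple $\ell'$-element $s\in\bG^{*F}$. It is \textit{strictly quasi-isolated} if $C^\circ_{\bG^*}(s)\,C_{\bG^*}(s)^F$ lies in no proper Levi subgroup. The following reduction was proved by Ruhstorfer under an assumption on stabilisers of characters, whose verification was completed in \cite{Sp3}.

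\begin{theorem}[{\cite[Section 3]{Ru1}}]\label{thm:ruh}
Suppose that $G$ is the universal covering group of $G/Z(G)$. Suppose that the strictly quasi-isolated blocks of $G$, and of the quasi-simple components of the groups $\bM^F$ for $F$-stable Levi subgroups $\bM$, are AM-good. Then all blocks of $G$ are AM-good.
\end{theorem}

For the rest of the section, $b$ is strictly quasi-isolated with non-central defect groups.

\subsection{The Brauer pair.}
By \cite[Theorem A]{KM15}, there are an $e$-split Levi subgroup $\bL$ and a character $\lambda\in\mathcal E(L,s)$ such that $b$ contains the constituents of $R_\bL^\bG(\lambda)$, and such that the following holds. Put $\bC=C^\circ_{\bG^*}(s)$ and $\bC_0=C^\circ_{\bL^*}(s)$.
\begin{enumerate}
\item[(J)] $Z^\circ(\bC_0)$ and $Z^\circ(\bL^*)$ have the same maximal $\Phi_e$-torus $\bS^*$, and $\lambda$ corresponds under Jordan decomposition to an $e$-cuspidal unipotent character of $\bC_0^F$.
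\end{enumerate}
Let $f$ be the block of $\lambda$.

\begin{proposition}\label{prop:pair}
The pair can be chosen so that {\rm(H)} holds, $b=f^G$ and $\bL\neq\bG$.
\end{proposition}

\begin{proof}
Suppose first that $\ell$ is bad for $\bG$, or that $\ell=3$ and $G={}^3D_4(q)$. By \cite[Theorem A]{En} for $s=1$ (see also \cite[Theorem 5.1]{Fa} and its proof), and by \cite[Theorem 1.2 and Sections 3--6]{KM13} and \cite{KM23} for $s\ne1$, we can choose the pair so that (H) holds with $Z(\bL)^F_\ell$ in place of $Z$, and $b=f^G$. These two groups can differ only if $\ell$ divides $|Z(G)|$, that is, for $E_6^\varepsilon(q)$ with $3\mid q-\varepsilon$. There a proper $\bL$ is a torus or has type $D_4$, so its centre is connected.

Now assume that we are in neither of these cases. Let $\bT^*$ be an $F$-stable maximal torus of $\bC_0$. The $\ell$-part $\phi_\ell$ of $\phi$ lies in its Weyl group. We claim that $\phi_\ell$ fixes $s$. Since $s=F(s)=\phi(s)^q$, the map $\phi$ acts on $\langle s\rangle$ as the power $q^{-1}$. Outside type $A$, $s$ has order at most $6$ \cite{Bo}, so $\Aut(\langle s\rangle)$ is a $2$-group. In type $A$, the group $C_{\bG^*}(s)^F$ permutes the eigenspaces of a lift of $s$, multiplying eigenvalues by $(q-\varepsilon)$-th roots of unity. It is transitive, as otherwise its orbits would define a proper Levi subgroup containing $\bC\,C_{\bG^*}(s)^F$. So $s^{q-\varepsilon}=1$ and $\phi(s)=s^{\varepsilon}$. This proves the claim.

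As $C_{\bG^*}(s)/\bC$ is an $\ell'$-group, $\phi_\ell$ lies in the Weyl group of $\bC$. It centralises $\bS^*$, so it lies in the Weyl group of $\bC_0$. Hence $\phi$ has $\ell'$-order on $Z^\circ(\bC_0)$, and $|Z^\circ(\bC_0)^F|_\ell=|\bS^{*F}|_\ell=|Z|$. By \cite[Proposition 4.3]{CE94}, the degree of an $e$-cuspidal unipotent character of $\bC_0^F$ has $\ell$-part $|\bC_0^F:Z^\circ(\bC_0)^F|_\ell$. Thus $\lambda(1)_\ell=|L:Z|_\ell$, and $f$ has defect group $Z$.

If $\ell\nmid|Z(G)|$, the centraliser conditions hold by \cite[Proposition 13.19]{CE04}. It remains to consider $G=SL_n^\varepsilon(q)$ with $\ell\mid q-\varepsilon$. Then (J) says that $\bC_0$ is a Coxeter torus of $\bL^*$, so the block sizes of $\bL$ are the lengths of $F$-orbits on the eigenvalues of an $F$-stable lift of $s$. As $s^{q-\varepsilon}=1$, the map $F$ multiplies all eigenvalues by one $\ell'$-root of unity, of order $r$ say. So
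\begin{equation}\label{eq:typeA}
\bL=SL_n\cap(GL_r)^m,\qquad Z=\Big\{(z_i)\in(C_{(q-\varepsilon)_\ell})^m:\prod z_i=1\Big\}.
\end{equation}
The $m$ coordinate characters of $Z$ are distinct because $\ell$ is odd. Hence $C_\bG(Z)=\bL$.

Now $b=f^G$ by \cite[Theorem 2.5]{CE99}. In all cases $\bL\ne\bG$, since the defect groups of $b$ are not central.
\end{proof}

\subsection{Normalisers of defect groups.}
Let $D$ be a defect group of $f$, regarded as a block of $N_f$. It is a defect group of $b'=f^N$, and $C_D(Z)=Z$. We can write $D=N_{D^+}(Z)$ for a defect group $D^+$ of $b$. If $\Aut(G)_D$ stabilises $Z$, then $N_{D^+}(D)=D$, so $D$ is a defect group of $b$.

\begin{lemma}\label{lem:char}
The group $\Aut(G)_D$ stabilises $Z$, unless $\ell=3$, $(q^e-1)_3=3$ and one of the following holds.
\begin{enumerate}[(a)]
\item $G=SL^\varepsilon_{3r}(q)$, $3\mid q-\varepsilon$, and $\bL$ is as in \eqref{eq:typeA} with $m=3$.
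\item $G=E_6^\varepsilon(q)$, $3\mid q-\varepsilon$, and $\bL$ has type $D_4$.
\item $G=G_2(q)$ and $b$ is the principal block.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z'\ne Z$ be an image of $Z$ under $\Aut(G)_D$, and put $Q=ZZ'/Z\neq1$. Both $Z$ and $Z'$ are abelian and normal in $D$, so $[Z,Q,Q]=1$ and $|Q|=|Z:Z\cap Z'|\geq|Z:C_Z(Q)|$. Both properties pass from $Z$ to its subgroup \eqref{eq:X}.

Let $w\in Q$ have order $\ell$. As a $\Z_\ell\langle w\rangle$-lattice, $X$ is a direct sum of copies of $\Z_\ell$, $\Z_\ell[\zeta_\ell]$ and the free lattice, and it is faithful. Since $(w-1)^2X\subseteq(q^e-1)X$, we get $\ell=3$ and $(q^e-1)_3=3$, and \textit{there is no free summand}. So $Q$ is elementary abelian, and the idempotents $(1+w+w^2)/3$ preserve $X$. Thus $X$ is the direct sum of its isotypic components for $Q$. A non-trivial component $\Z_3[\zeta_3]^m$ contributes $3^m$ to the index of the fixed points in $X/3X$. By faithfulness, the rank of $Q$ is at most the number of these components. The inequality for $|Q|$ now forces equality here, and $m=1$ for each component. So we can choose $w$ with $[X,w]$ of rank $2$.

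Note that $w$ lies in no subgroup $\mathfrak A_4$ of $N/L$. Otherwise it would permute cyclically the three non-trivial eigenlattices of the Klein four subgroup, giving a free summand.

Suppose that $G$ is classical. Except in type $A$ with $3\mid q-\varepsilon$, the lattice $X$ has a basis permuted up to sign by $N$, so $w$ has a free summand. In the excepted case, \eqref{eq:typeA} gives $X=\{x\in\Z_3^m:\sum x_i=0\}$, and $w$ is a $3$-cycle. For $m\geq4$ there is again a free summand. This leaves (a).

Suppose that $G$ is exceptional. The element $w$ stabilises $f$, and $C_{\bG^*}(s)/\bC$ is a $3'$-group. So under duality $w$ lies in $N_{\bC^F}(\bC_0)/\bC_0^F$. As $e\le2$, this is a Weyl group acting on $X_*(\bS^*)$, and $w$ lies in a parabolic subgroup of type $A_2$ or $G_2$. If its irreducible component had rank at least $3$, then $w$ would lie in a parabolic subgroup of type $A_3$ or $B_3$, hence in an $\mathfrak A_4$. So the component has type $A_2$ or $G_2$.

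By the list of unipotent $e$-cuspidal pairs \cite{BMM}, the corresponding factors of $(\bC,\bC_0)$ are $A_2$, $G_2$ or ${}^3D_4$ with a torus, or have type $(E_6,D_4)$ or $(E_8,E_6)$. The last pair does not have central $3$-defect \cite{En}. The quasi-isolated $3'$-elements $s\ne1$ have the following centraliser types \cite{Bo}:
\begin{gather*}
G_2:\ A_1^2;\qquad{}^3D_4:\ A_1^4;\qquad F_4:\ B_4,\ C_3A_1,\ A_3A_1;\qquad E_6:\ A_5A_1;\\
E_7:\ D_6A_1,\ A_7,\ E_6,\ A_3^2A_1,\ D_4A_1^2;\qquad E_8:\ D_8,\ E_7A_1,\ A_7A_1,\ D_5A_3,\ A_4^2 .
\end{gather*}
Here for ${}^3D_4$ only the strictly quasi-isolated class is listed, and the factor $D_4$ in $E_7$ is never twisted by triality. If $\bG=E_7$ and $\bC$ has type $E_6$, then $\bL$ has type $D_4$, and $w$ lies in an $\mathfrak A_4$ inside $N/L=W(B_3)$. If $G={}^3D_4(q)$ and $s=1$, then $|Q|=3$, whereas $|Z|=27$ and $|C_Z(w)|=3$. Only (b) and (c) remain.
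\end{proof}

\begin{lemma}\label{lem:exc}
In cases (a) and (b), suppose that $\Aut(G)_D$ does not stabilise $Z$. Then $D\cong3^{1+2}_+$ is a defect group of $b$, and $N_G(D)=R\times\bK^F$, where $R=D\rtimes Q_8$ and $\bK=C^\circ_\bG(D)$. Both factors are stable under $\Aut(G)_D$.
\end{lemma}

\begin{proof}
Here $Z\cong C_3^2$ and $N/L\cong\mathfrak S_3$. So $D=ZZ'\cong3^{1+2}_+$ and $Z(D)\leq Z(G)$. We claim that $N_\bG(\bK)=\bH\times\bK$ with $D\leq\bH\cong SL_3$.

In case (a) the natural module is a multiple of a faithful irreducible $D$-module. The resulting tensor decomposition gives the claim, with $\bK=SL_r$.

In case (b) an element of $Z'\setminus Z$ induces a triality on $[\bL,\bL]$, so $\bK$ has type $G_2$ or $A_2$. Let $Z_1,\dots,Z_4$ be the subgroups of order $9$ of $D$. Decomposing the Lie algebra under $D/Z(D)$ gives $\sum\dim C_\bG(Z_i)=78+3\dim\bK$. The terms for $Z$ and $Z'$ equal $30$. The other two are at least $24$, the least dimension of the centraliser of an automorphism of order $3$ of $E_6$. So $\dim\bK>8$, and $\bK$ is the subgroup $G_2$ of $D_4$. Its normaliser is the maximal subgroup $SL_3\times G_2$ \cite{LS}, as claimed.

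Now $D$ is a Sylow $3$-subgroup of $\bH^F\cong SL_3^\varepsilon(q)$, and its normaliser there is $R=D\rtimes Q_8$ because $(q-\varepsilon)_3=3$. This gives $N_G(D)$ and the stability of both factors. Finally, $D$ is self-centralising in $D^+$ and $N_G(D)/DC_G(D)$ is a $3'$-group, so $D=D^+$.
\end{proof}

\subsection{The inductive condition.}
We use the inductive McKay condition, which holds for every quasi-simple group $G$ \cite{CS}. For a Sylow $\ell$-subgroup $P$, it provides an $\Aut(G)_P$-equivariant bijection $\Irr_{\ell'}(G)\to\Irr_{\ell'}(N_G(P))$ with equal factor sets and property (B1).

\begin{theorem}\label{thm:qi}
Suppose that all non-abelian simple groups of order less than $|G/Z(G)|$ are AM-good. Then every strictly quasi-isolated block $b$ of $G$ is AM-good.
\end{theorem}

\begin{proof}
Blocks of central defect are trivially AM-good, so take $(\bL,f)$ as in Proposition~\ref{prop:pair}. Then $N<G$, and Theorem~\ref{thm:red} applies to $N$. Let $c_0$ be the Brauer correspondent of $b'$ in $N_N(D)$, and put $\Gamma=\Aut(G)_{Z,b',D}$. Composing with Theorem~\ref{thm:bij}, we obtain a $\Gamma$-equivariant bijection
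\begin{equation}\label{eq:comp}
\Irr_0(b)\to\Irr_0(c_0),\qquad\chi\mapsto\psi_0,\qquad\text{with }\chi\geq_b\psi_0 .
\end{equation}
If $\Aut(G)_D$ stabilises $Z$, then $N_N(D)=N_G(D)$, the block $c_0$ is the Brauer correspondent of $b$, and $\Gamma=\Aut(G)_{b,D}$. So $b$ is AM-good.

In case (c) of Lemma~\ref{lem:char}, a Sylow $3$-subgroup is self-centralising, so $G$ and its Sylow normaliser each have a single block of maximal defect. As $\Out(G)$ is cyclic, the inductive McKay condition and Lemma~\ref{lem:twist}, with $A_0=GC_A(G)$, show that $b$ is AM-good.

There remains the situation of Lemma~\ref{lem:exc}. The group $Q_8$ is transitive on the four subgroups of order $9$ of $D$. Hence $N_N(D)=R_0\times\bK^F$ with $R_0=D\rtimes Z(Q_8)$, and $\Gamma$ has the same image in $\Out(G)$ as $\Aut(G)_{b,D}$. Let $c$ be the Brauer correspondent of $b$, and let bars denote quotients by $Z(D)$. For some $\Gamma$-invariant character $\theta$ of $\bK^F$ of defect zero,
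\[\Irr_0(c)=\Irr(\overline R)\times\{\theta\},\qquad\Irr_0(c_0)=\Irr(\overline R_0)\times\{\theta\}.\]
Put $H_1=N_G(D)\rtimes\Gamma$ and $H_0=N_N(D)\rtimes\Gamma$. Conjugation gives a homomorphism $H_1\to\Aut(\overline R)=\overline D\rtimes GL_2(3)$. It is trivial on $C_{H_1}(D)$, because $C_R(D)=Z(D)$. It maps $H_0$ into $\overline D\rtimes B$, where $B$ is the stabiliser of the line $\overline Z$.

The group $B/\{\pm1\}\cong GL_2(3)/Q_8\cong\mathfrak S_3$ has three fixed points and one orbit of length three on each of $\Irr(\overline R)$ and $\Irr(\overline R_0)$. Choose an equivariant bijection $\rho_0\mapsto\rho$. Since $\mathfrak S_3$ has cyclic Sylow subgroups, $\rho$ and $\rho_0$ extend to their stabilisers in $\overline D\rtimes GL_2(3)$ and $\overline D\rtimes B$. Pull these extensions back, and tensor both with the same projective representation of $H_1/R$ associated with $\theta$. The results have equal factor sets, and on $C_{H_1}(D)$ they are multiples of that one representation. Therefore $\psi_1=\rho\times\theta$ and $\psi_0=\rho_0\times\theta$ satisfy $\psi_1\geq_b\psi_0$.

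Use the same projective representation $\cP_0$ for $\psi_0$ here and in \eqref{eq:comp}. The corresponding $\cP$ and $\cP_1$ for $\chi$ and $\psi_1$ have equal factor sets and satisfy (B1). Also
\[\cP(\fc^+)\equiv\cP_0((\fc\cap H_0)^+)\equiv\cP_1((\fc\cap H_1)^+)\]
for every $G$-orbit $\fc$. So $\chi\geq_b\psi_1$, and $\chi\mapsto\psi_1$ is the required bijection.
\end{proof}

\section{PROOF OF THEOREM~\ref{thm:main}}\label{sec:proof}

\begin{proof}
The case $\ell=2$ is \cite{Ru3}. Let $\ell$ be odd. By Theorem~\ref{thm:red} it suffices to show that every non-abelian finite simple group is AM-good. Let $S$ be a counterexample of least order, with universal covering group $G$.

The alternating groups are AM-good by \cite[Section 8]{Sp1}, and the Suzuki and Ree groups by \cite{Ma}. For the sporadic groups, the Tits group and the groups with exceptional Schur multiplier we use Breuer's verification \cite{Bre}. By the classification, $G=\bG^F$, where $\bG$ is simple and simply connected in characteristic $p$ and $F$ is a Frobenius morphism.

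Suppose $p=\ell$. For $p\geq5$ this case is treated in \cite[Section 8]{Sp1}, and the following argument also covers $p=3$. Let $U$ be a Sylow $p$-subgroup. The blocks of positive defect of $G$, and the blocks of $N_G(U)$, have defect group $U$ and are determined by their characters on $Z(G)$ \cite[Chapter 6]{CE04}. So the bijection in the inductive McKay condition respects the Brauer correspondence. For $A=G\rtimes\Aut(G)_{U,\chi}$ we have $C_A(U)=Z(U)C_A(G)$ \cite[Section 3.1]{GLS}. Hence (B2) need only be checked on $GC_A(G)$, where it follows from (B1) and the correspondence of blocks. Thus $S$ is AM-good.

So $p\neq\ell$. By minimality and Theorem~\ref{thm:qi}, the strictly quasi-isolated blocks of $G$ are AM-good. By minimality again, so are the blocks of the components of its proper Levi subgroups. Theorem~\ref{thm:ruh} now shows that $S$ is AM-good, a contradiction.
\end{proof}

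\end{document}
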